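\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[english]{babel}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\per}{\operatorname{per}}

\title{A short proof of the fixed point theorem for higher rank algebraic groups over local fields acting on symmetric spaces of infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Abstract}

\textit{Let $G$ be an almost simple algebraic group of rank at least two over a non-archimedean local field. Viola proved that, if the field has characteristic zero and its residue field is not $\F_2$, then $G$ has a fixed point whenever it acts continuously and isometrically on a simply connected infinite-dimensional symmetric space of finite rank with non-positive curvature operator. We give a short proof: a triangle that almost minimizes the perimeter, among those with vertices in the fixed sets of three compact subgroups, either has two equal vertices or has angle sum greater than $\pi$. The proof works over every non-archimedean local field and for every Hadamard manifold, and the result passes to all cocompact lattices of $G$.}

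\section{Introduction}

A representation that preserves a Hermitian form of finite index on a Hilbert space gives an isometric action on a non-positively curved symmetric space of infinite dimension and finite rank. Groups of rank one over non-archimedean local fields, such as $\SL_2(\mathbb{Q}_p)$, have unbounded actions of this kind \cite{bim}, and so do various groups acting on non-affine buildings \cite{clt}. Viola showed that almost simple groups of higher rank have none, provided that the field has characteristic zero and at least three residue classes (\cite{viola}, Theorem 1.1).

The purpose of this paper is to give a short proof of Viola's theorem. By a \textit{Hadamard manifold} we mean a complete simply connected Riemannian manifold of non-positive sectional curvature, modelled on a Hilbert space of finite or infinite dimension. We obtain the theorem in the following stronger form:

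\begin{thm} \label{Main}
Let $\mathbf{G}$ be a connected almost $\F$-simple linear algebraic group of $\F$-rank at least two, where $\F$ is any non-archimedean local field. If $G=\mathbf{G}(\F)$ acts continuously and isometrically on a Hadamard manifold $X$, then some point of $X$ is fixed by $G$. In particular, this holds when $X$ is a simply connected symmetric space with non-positive curvature operator, of any dimension and any rank.
\end{thm}

Viola also treats cocompact lattices when the residue field is large compared with the rank. That restriction can be removed as well:

\begin{thm} \label{Lattice}
Let $\Gamma$ be a cocompact lattice in a group $G$ as in Theorem \ref{Main}. Then every isometric action of $\Gamma$ on a Hadamard manifold has a fixed point.
\end{thm}

The proof in \cite{viola} reduces to $\SL_3(\F)$ and $\Sp_4(\F)$, passes to a torsion-free cocompact lattice, and then has two stages. In the first, Wang's harmonic maps \cite{wang} and the finite telescopic dimension of $X$ give a fixed point in $X\cup\partial X$. In the second, a fixed point in $X$ is obtained by induction on the rank, using the classification of the spaces $X$, their isometry groups and de Rham decompositions, Levi decompositions, and Property (T). Harmonic maps were also used by Izeki and Nayatani (\cite{in}, Theorem 2; see also \cite{gromov}), who reach a fixed point in an infinite-dimensional Hadamard manifold through a Bochner formula and the Jost--Mayer gradient flow. With the standard weights, their criterion covers cocompact lattices in $\SL_3(\F)$, and those in $\Sp_4(\F)$ when the residue field has at least seven elements. Of all these ingredients we keep only the passage to $\SL_3$ and $\Sp_4$ and the eigenvalues of the links in their buildings, whose use goes back to Garland \cite{garland}.

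The closest precedent for our argument is the preprint of Lavy \cite{lavy}. The idea of choosing a minimal triangle with vertices in three fixed sets, and showing that its angle sum exceeds $\pi$, appears there as a non-linear form of the angle criteria for Property (T) of Dymara--Januszkiewicz, Ershov--Jaikin-Zapirain, and Kassabov \cite{dj,ej,kassabov}. Lavy's criterion concerns finite subgroups whose three angles are all greater than $\pi/3$. In infinite dimension it needs a lower curvature bound and an ultralimit, because a minimal triangle is not known in advance to exist. In the linear setting, the fact that the angle criterion holds for all thick affine buildings of dimension at least two is due to Grinbaum-Reizes and Oppenheim \cite{gro,oppenheim}. What we add is that a minimal triangle is not needed. Ekeland's principle \cite{ekeland}, applied to the perimeter, gives an almost minimal triangle, and one of its vertices is already a fixed point. Thus no boundary, flow, or limit space enters the proof.

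We use the Riemannian structure of $X$ only through the following property, in which $\angle_x(y,z)$ is the Alexandrov angle between the segments $[x,y]$ and $[x,z]$.

\begin{dfn} \label{familyE}
The family $\mathcal{E}$ consists of the non-empty complete CAT(0) spaces $X$ with \textit{Euclidean angles}: for all $x\in X$ and $y_1,\ldots,y_r\in X\setminus\{x\}$, there are unit vectors $a_1,\ldots,a_r$ in a Euclidean space such that
$$\langle a_i,a_j\rangle=\cos\angle_x(y_i,y_j)\quad\text{for all } i,j.$$
\end{dfn}

\begin{rmk} \label{manifolds}
Every Hadamard manifold $X$ belongs to $\mathcal{E}$. Indeed, by the Cartan--Hadamard theorem (\cite{lang}, IX.3), each $\exp_x$ is a diffeomorphism that preserves distances from the origin and decreases no distance. Applied at the midpoint of a segment, this turns the parallelogram law into the CAT(0) inequality. Since the differential of $\exp_x$ at $0$ is the identity, we have $d(\exp_x ta,\exp_x tb)=t\|a-b\|+o(t)$ as $t\to0^+$. Alexandrov angles are therefore Riemannian angles, and we can take for $a_i$ the unit vector in $T_xX$ pointing to $y_i$.

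The symmetric spaces in Theorem \ref{Main} are Hadamard manifolds: they are complete because they are homogeneous, and a non-positive curvature operator gives non-positive sectional curvature (\cite{duchesne}, Sections 3.1 and 1.1).
\end{rmk}

We will need three textbook facts about a non-empty complete CAT(0) space.
\begin{enumerate}[label=(C\arabic*)]
\item A group of isometries with a bounded orbit has a fixed point (\cite{bh}, II.2.8).
\item For every $y$, the function $d(\cdot,y)$ is convex. If $y,z\neq x$, its derivative at $x$ along the unit speed segment $[x,z]$ is $-\cos\angle_x(y,z)$ (\cite{bh}, II.2.2 and II.3.6).
\item The angles of a triangle with distinct vertices have sum at most $\pi$ (\cite{bh}, II.1.7).
\end{enumerate}

The first step is the reduction to two groups. It is the usual argument with Mautner's lemma, as in the proof of Property (T) (\cite{bhv}, Section 1.6).

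\begin{prp} \label{reduction}
Let $G$ be as in Theorem \ref{Main} and let $X$ be a complete CAT(0) space. If all continuous isometric actions of $\SL_3(\F)$ and $\Sp_4(\F)$ on $X$ have a fixed point, then so do those of $G$.
\end{prp}

\begin{proof}
Let $G^+$ be the subgroup of $G$ generated by the $\F$-points of the unipotent radicals of the parabolic $\F$-subgroups. We use the following results of Borel and Tits, valid in every characteristic.
\begin{itemize}
\item There is an $\F$-homomorphism $\varphi:\mathbf{H}\to\mathbf{G}$ with finite kernel, where $\mathbf{H}$ is $\SL_3$ or $\Sp_4$ (\cite{margulis}, Proposition I.1.6.2).
\item The $\F$-points of the unipotent radicals of any two opposite proper parabolic $\F$-subgroups generate $G^+$ (\cite{boreltits}, Proposition 6.2).
\item $G^+$ is closed and normal, and $G/G^+$ is compact (\cite{boreltits}, Proposition 6.14).
\end{itemize}

Let $G$ act on $X$. By hypothesis, $\varphi(\mathbf{H}(\F))$ fixes a point $x$. Let $\mu$ be the composition of $\varphi$ with a non-trivial diagonal cocharacter of $\mathbf{H}$, and put $h=\mu(\varpi)$ for a uniformizer $\varpi$ of $\F$, so that $hx=x$. As $\mu$ is non-trivial and $\mathbf{G}$ is semisimple, $\mu$ and $\mu^{-1}$ define opposite proper parabolic $\F$-subgroups. Their unipotent radicals $\mathbf{U}^\pm$ satisfy $h^{\pm n}uh^{\mp n}\to1$ as $n\to+\infty$, for all $u\in\mathbf{U}^\pm(\F)$. For such $u$,
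$$d(ux,x)=d(h^{\pm n}uh^{\mp n}x,x)\longrightarrow0,$$
so $ux=x$. Hence $G^+$ fixes $x$. The orbit $Gx$ is then a continuous image of the compact group $G/G^+$, and (C1) applies.
\end{proof}

In view of Remark \ref{manifolds}, Theorem \ref{Main} now comes down to the following statement:

\begin{thm} \label{main}
Let $H$ be $\SL_3(\F)$ or $\Sp_4(\F)$, over any non-archimedean local field $\F$. Every continuous isometric action of $H$ on a space $X\in\mathcal{E}$ has a fixed point.
\end{thm}

Section 2 contains the proof of Theorem \ref{main}. In Section 3, which is not needed for Theorem \ref{Main}, we deduce Theorem \ref{Lattice} by inducing the action from $\Gamma$ to $G$.

\section{Fixing a point in rank two}

Throughout this section, $H$ acts on $X\in\mathcal{E}$ as in Theorem \ref{main}, and $q\geq2$ is the cardinality of the residue field of $\F$.

\subsection{The building of $H$ and the spectrum of its links}

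We recall the standard description of the Bruhat--Tits building of $H$ (\cite{garrett}, Chapters 19 and 20; \cite{tits}, 3.5.4). It is a two-dimensional simplicial complex in which any two chambers are joined by a gallery. The group $H$ preserves the three types of vertices and is transitive on chambers, and vertex stabilizers are compact.

Fix a chamber with vertices $v_0,v_1,v_2$ and let $K_i$ be the stabilizer of $v_i$. By induction on the length of a gallery, $H$ is generated by the stabilizers of the three edges of this chamber. Given $i\neq j$, each of these edges contains $v_i$ or $v_j$, so
\begin{equation} \label{generate}
H=\langle K_i,K_j\rangle\qquad(i\neq j).
\end{equation}

The link of $v_i$ is a finite $(q+1)$-regular bipartite graph. We denote its two sides by $P$ and $L$ (points and lines), their common cardinality by $n$, and adjacency by $p\sim\ell$. The group $K_i$ preserves $P$ and $L$ and is transitive on the edges. The link is a generalized $m_i$-gon, where $(m_0,m_1,m_2)$ is $(3,3,3)$ for $\SL_3$ and, in a suitable order, $(2,4,4)$ for $\Sp_4$. We use the following consequences:
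\begin{itemize}
\item if $m_i=2$, every point is adjacent to every line;
\item if $m_i=3$, two distinct lines have exactly one common neighbor;
\item if $m_i=4$, there is no cycle of length four, and a point and a line that are not adjacent are joined by exactly one path of length three.
\end{itemize}

Set
$$\lambda_i=\frac{2\sqrt q}{q+1}\cos\frac{\pi}{m_i}.$$
Since $2\sqrt q<q+1$, we have $\arccos\lambda_i\geq\pi/m_i$, with strict inequality if $m_i>2$. For both groups $\sum_i\pi/m_i=\pi$, so $\sum_i\arccos\lambda_i>\pi$. We can therefore fix, once and for all, a small $\varepsilon>0$ such that
\begin{equation} \label{excess}
\sum_{i=0}^2\arccos(\lambda_i+\varepsilon/2)>\pi.
\end{equation}

The next lemma is the simplest case of the eigenvalue computation of Feit and Higman \cite{feithigman}.

\begin{lem} \label{eigen}
Let $(a_p)_{p\in P}$ and $(b_\ell)_{\ell\in L}$ be unit vectors in a Euclidean space, indexed by the vertices of the link of $v_i$, and let $\bar a$ and $\bar b$ be the averages of the two families. Then
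$$\frac1{n(q+1)}\sum_{p\sim\ell}\langle a_p,b_\ell\rangle\leq\langle\bar a,\bar b\rangle+\lambda_i.$$
\end{lem}

\begin{proof}
Let $M$ be the $P\times L$ incidence matrix, and write $J$ for a matrix with all entries equal to $1$. Counting walks gives
$$M=J,\qquad M^TM=qI+J,\qquad MM^TM=2qM+J$$
for $m_i=2,3,4$ respectively. In the last case, an adjacent pair is joined by $2q+1$ walks of length three, all of which backtrack. On the functions $f:L\to\mathbb{R}$ of sum zero, the symmetric operator $B=M^TM$ thus satisfies $B=0$, $B=qI$, or $B^2=2qB$. Its eigenvalues there are at most $0$, $q$, or $2q$, so in each case $\|Mf\|\leq(q+1)\lambda_i\|f\|$.

We apply this coordinatewise to $f(\ell)=b_\ell-\bar b$, for which $\sum_\ell\|f(\ell)\|^2\leq n$. The Cauchy--Schwarz inequality gives
\[
\sum_{p\sim\ell}\langle a_p,b_\ell\rangle-n(q+1)\langle\bar a,\bar b\rangle=\sum_{p}\langle a_p,(Mf)(p)\rangle\leq n(q+1)\lambda_i.\qedhere
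\]
\end{proof}

\subsection{Existence of almost minimal triangles}

Let $X_i$ be the set of points of $X$ fixed by $K_i$. It is closed, and it is non-empty by (C1) because $K_i$ is compact. Hence $T=X_0\times X_1\times X_2$ is a non-empty complete metric space for the sum $\delta$ of the distances in the three factors. For $t=(x_0,x_1,x_2)\in T$ we put
$$\per(t)=d(x_0,x_1)+d(x_1,x_2)+d(x_2,x_0).$$

\begin{dfn}[Almost minimal triangle]
A triangle $t\in T$ is \textit{almost minimal} if $\per(t)\leq\per(s)+\varepsilon\,\delta(s,t)$ for all $s\in T$.
\end{dfn}

\begin{prp} \label{existence}
There is an almost minimal triangle.
\end{prp}

\begin{proof}
This is Ekeland's principle \cite{ekeland} for the continuous function $\per\geq0$, and we recall its proof. The set $S(t)=\{s\in T:\per(s)+\varepsilon\,\delta(s,t)\leq\per(t)\}$ is closed and contains $t$, and $S(s)\subseteq S(t)$ whenever $s\in S(t)$. Starting from any $t_0$, choose $t_{r+1}\in S(t_r)$ with $\per(t_{r+1})\leq\inf_{S(t_r)}\per+2^{-r}$. Then $\varepsilon\,\delta(s,t_{r+1})\leq2^{-r}$ for all $s\in S(t_{r+1})$, so the nested sets $S(t_r)$ intersect in a single point $t$. It follows that $S(t)=\{t\}$, and $t$ is almost minimal.
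\end{proof}

\subsection{Almost minimal triangles have large angles}

\begin{prp} \label{angles}
Let $(x_0,x_1,x_2)$ be an almost minimal triangle with distinct vertices, and let $\{i,j,k\}=\{0,1,2\}$. Then
$$\cos\angle_{x_i}(x_j,x_k)\leq\lambda_i+\varepsilon/2.$$
\end{prp}

\begin{proof}
Exchanging $j$ and $k$ if necessary, we may assume that the sides of the link of $v_i$ are $P=K_iv_j$ and $L=K_iv_k$. For $g\in K_i$ put $y_{gv_j}=gx_j$ and $z_{gv_k}=gx_k$. As $x_j\in X_j$ and $x_k\in X_k$, this unambiguously defines points $y_p$ and $z_\ell$ for $p\in P$ and $\ell\in L$, all different from $x_i$. Definition \ref{familyE}, applied at $x_i$ to all these points together, provides corresponding unit vectors $a_p$ and $b_\ell$.

Since $K_i$ fixes $x_i$ and is transitive on the edges of the link, we have $\langle a_p,b_\ell\rangle=\cos\angle_{x_i}(x_j,x_k)$ whenever $p\sim\ell$. Lemma \ref{eigen} therefore gives
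\begin{equation} \label{cosine}
\cos\angle_{x_i}(x_j,x_k)\leq\langle\bar a,\bar b\rangle+\lambda_i.
\end{equation}

To bound $\langle\bar a,\bar b\rangle$, consider the continuous, convex, $K_i$-invariant function
$$\Phi(x)=\frac1n\sum_{p\in P}d(x,y_p)+\frac1n\sum_{\ell\in L}d(x,z_\ell)+\varepsilon\,d(x,x_i)$$
on $X$. For $x\in X_i$ it equals $d(x,x_j)+d(x,x_k)+\varepsilon\,d(x,x_i)$. Comparing our triangle with the one in which $x_i$ is replaced by $x$, we get $\Phi(x)\geq\Phi(x_i)$ for all $x\in X_i$. Every non-empty sublevel set $\{\Phi\leq c\}$ is closed, convex, and $K_i$-invariant, so it meets $X_i$ by (C1). Hence $x_i$ minimizes $\Phi$ on the whole of $X$.

In particular, the derivatives of $\Phi$ at $x_i$ along the segments $[x_i,y_p]$ and $[x_i,z_\ell]$ are non-negative. By (C2), this says that
$$\langle a_p,\bar a+\bar b\rangle\leq\varepsilon\quad\text{and}\quad\langle b_\ell,\bar a+\bar b\rangle\leq\varepsilon$$
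for all $p$ and $\ell$. Averaging over $p$ and over $\ell$ and adding, we find
$$4\langle\bar a,\bar b\rangle\leq\|\bar a+\bar b\|^2\leq2\varepsilon.$$
The proposition now follows from \eqref{cosine}.
\end{proof}

\subsection{Conclusion} \label{conclusion}

Let $(x_0,x_1,x_2)$ be the triangle given by Proposition \ref{existence}. If its vertices were distinct, its angle sum would exceed $\pi$ by Proposition \ref{angles} and \eqref{excess}, contradicting (C3). So $x_i=x_j$ for some $i\neq j$. This point is fixed by $K_i$ and $K_j$, and hence by $H$ in view of \eqref{generate}.

This proves Theorem \ref{main}. By Proposition \ref{reduction}, every continuous isometric action of $G$ on a space in $\mathcal{E}$ has a fixed point, and Theorem \ref{Main} follows by Remark \ref{manifolds}. \qed

\begin{rmk}
The residue field enters only through the inequality $2\sqrt q<q+1$. For $\Sp_4$ with $q=2$, a case left out in \cite{viola}, the three angles $\arccos\lambda_i$ are $\pi/2$, $\arccos(2/3)$, and $\arccos(2/3)$, with a sum of about $186^\circ$.
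\end{rmk}

\section{Obtaining a fixed point for cocompact lattices}

We prove Theorem \ref{Lattice} for every $X\in\mathcal{E}$, using induction of isometric actions (\cite{monod}, Section 5). Let $\Gamma$ act isometrically on $X$. Choose a point $o\in X$ and a relatively compact Borel fundamental domain $D$ for $G/\Gamma$. Let $Y$ be the space of measurable maps $f:G\to X$ with separable range, up to null sets, such that $f(g\gamma)=\gamma^{-1}f(g)$ for $\gamma\in\Gamma$ and $\int_Dd(f(g),o)^2\,dg<\infty$. With the metric
$$d(f,f')^2=\int_Dd(f(g),f'(g))^2\,dg,$$
$Y$ is a complete CAT(0) space, its affinely parametrized geodesics are given pointwise by those of $X$, and $G$ acts on it continuously and isometrically by left translation.

\begin{lem} \label{induced}
The space $Y$ belongs to $\mathcal{E}$.
\end{lem}

\begin{proof}
In any CAT(0) space, put $\langle y,z\rangle_x=d(x,y)\,d(x,z)\cos\angle_x(y,z)$, with value $0$ if $y=x$ or $z=x$. The space has Euclidean angles exactly when all the kernels $\langle\cdot,\cdot\rangle_x$ are positive semidefinite. If $y_t$ denotes the point of $[x,y]$ at distance $t\,d(x,y)$ from $x$, the definition of the angle gives
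$$\langle y,z\rangle_x=\lim_{t\to0^+}\tfrac12\left(d(x,y)^2+d(x,z)^2-t^{-2}d(y_t,z_t)^2\right).$$
By the triangle inequality, the expression under the limit is at most $d(x,y)\,d(x,z)$ in absolute value. For $f,f_1,f_2\in Y$, dominated convergence therefore yields
$$\langle f_1,f_2\rangle_f=\int_D\langle f_1(g),f_2(g)\rangle_{f(g)}\,dg,$$
and an integral of positive semidefinite kernels is positive semidefinite.
\end{proof}

By Lemma \ref{induced} and Section \ref{conclusion}, $G$ fixes some $f\in Y$. A map invariant under all left translations is almost everywhere constant, and the relation $f(g\gamma)=\gamma^{-1}f(g)$ shows that its value is fixed by $\Gamma$. This proves Theorem \ref{Lattice}. \qed

\end{document}
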